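\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\numberwithin{corollary}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\supp}{\operatorname{supp}}

\title{Quantum ergodic surfaces with all possible quantum limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all quantum limits (semiclassical measures) of the Laplacian for a class of closed surfaces with chaotic geodesic flow. In each conformal class on a surface of genus at least two we consider a complete space of $C^{1,1}$ metrics of nonpositive curvature. For a Baire generic metric in this space the curvature is negative almost everywhere, the geodesic flow is weak mixing with positive entropy, and the eigenfunctions are quantum ergodic. We show that the quantum limits are exactly the probability measures invariant under the geodesic flow and time reversal. Moreover, each such measure is attained along a subsequence with at least $X^{4/7}$ eigenvalues below $X$, for arbitrarily large $X$. The proofs combine a conformal flattening of self-intersecting closed geodesics with spectral averaging.
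\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold, and let $\varphi_0,\varphi_1,\ldots$ be an orthonormal basis of Laplace eigenfunctions, with eigenvalues $0=E_0<E_1\le\cdots$. A normalized eigenfunction $\varphi$ defines a functional
\[
\mu_\varphi(f)=\langle \Op(f)\varphi,\varphi\rangle_{L^2(g)},\qquad f\in C^\infty(S^*M),
\]
where $\Op(f)$ is a pseudodifferential operator of order zero with principal symbol $f$. The limit points of $\mu_\varphi$ as the eigenvalue grows are the \emph{quantum limits}, and determining them is one of the basic problems of quantum chaos \cite[Problem~3.1]{Zsurvey}. Every quantum limit is a probability measure invariant under the geodesic flow. If the flow is ergodic, then $\mu_{\varphi_j}$ tends to the Liouville measure $\mu_L$ along a subsequence of density one, by the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shn,Z87,CdV}.

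This leaves open what the remaining eigenfunctions can do. Kurlberg, Lester and Rosenzweig \cite{KLR}, continuing \cite{KR}, studied the question for a point scatterer on the square torus, which is quantum ergodic \cite{KU}. They showed that in momentum space the whole mass can localize on any limit of lattice points on circles. Under a hypothesis of twin prime type they obtained, at strong coupling, all convex combinations of two such limits. They present this as a step towards a classification of the quantum limits of a quantum ergodic system.

Here we carry out such a classification, unconditionally and in the full phase space, for the Laplace--Beltrami operator on a class of closed surfaces with chaotic geodesic flow. On these surfaces every measure that is not excluded by symmetry is a quantum limit.

\subsection{Description of the model}\label{sec:model}
From now on $M$ is a closed connected oriented surface of genus at least two. Fix any hyperbolic metric $g_0$ on $M$, with Laplacian $\Delta_0\le0$ and Hessian $\nabla_0^2$. The conformal metric $g=e^{2\sigma}g_0$ has Laplacian $e^{-2\sigma}\Delta_0$ and curvature
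\[
K_g=-e^{-2\sigma}(1+\Delta_0\sigma).
\]
We work in the space
\[
\G=\{e^{2\sigma}g_0:\ \sigma\in C^{1,1}(M),\ \ \Delta_0\sigma\ge-1\ \text{ and }\ \nabla_0^2\sigma\le g_0\ \text{ almost everywhere}\},
\]
with the distance $\|\sigma-\sigma'\|_{H^2}$. The first inequality says that $K_g\le0$, and the two together confine the eigenvalues of $\nabla^2_0\sigma$ to $[-2,1]$. Hence $\G$ is a complete metric space, and convergence in $\G$ implies convergence in $C^1$.

Let $\G_0\subset\G$ consist of the smooth metrics for which both inequalities are strict everywhere. These have negative curvature, and they are dense in $\G$. Indeed, mollifying $\sigma$ in charts and patching with a partition of unity preserves the inequalities up to a uniform error $o(1)$, and we may then multiply by a constant slightly less than one.

We regard $S^*M$ as the bundle of rays in $T^*M$, so that neither $S^*M$ nor $\Op$ depends on $g\in\G$. The geodesic vector field $X_g$ involves only $\sigma$ and $d\sigma$, so it is Lipschitz and generates a flow $\Phi_g^t$. By Gronwall's inequality the flow depends continuously on $g\in\G$, uniformly for bounded $t$. By approximation it preserves the Liouville probability measure $\mu_L$ of $g$.

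Write $\mathcal Q(g)$ for the set of quantum limits of $g$. Write $\M(g)$ for the set of probability measures on $S^*M$ which are invariant under $\Phi^t_g$ and under time reversal $(x,\xi)\mapsto(x,-\xi)$. Limits of real eigenfunctions always lie in $\M(g)$ (Lemma~\ref{lem:limit}), so $\mathcal Q(g)\subset\M(g)$ whenever the spectrum is simple. For a closed geodesic $\gamma$, let $\mu_\gamma\in\M(g)$ be the measure giving mass $1/2$ to each of the two closed orbits above $\gamma$.

\subsection{Results}
Our main result is the following classification.

\begin{theorem}\label{thm:main}
There is a dense $G_\delta$ subset $\G^*$ of $\G$ such that the following hold for every $g\in\G^*$.
\begin{enumerate}
\item The curvature is negative almost everywhere. With respect to $\mu_L$, the geodesic flow is weak mixing, hence ergodic, and has positive entropy.
\item All eigenvalues are simple, and $\mu_{\varphi_j}\to\mu_L$ along a subsequence of density one.
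\item We have $\mathcal Q(g)=\M(g)$.
\end{enumerate}
\end{theorem}

Thus the quantum limits of a single quantum ergodic Laplacian can include all symmetric invariant measures: periodic or singular continuous, ergodic or not, of zero or of positive entropy. One special case is the following.

\begin{corollary}
Let $g\in\G^*$. For every closed geodesic $\gamma$ and every $c\in[0,1]$, the measure $c\mu_\gamma+(1-c)\mu_L$ is a quantum limit.
\end{corollary}

There are $\asymp X$ eigenvalues below $X$. The subsequences we construct have density zero, as they must, but they are polynomially large.

\begin{theorem}\label{thm:count}
Let $g\in\G^*$ and $\mu\in\M(g)$. There is a set $\mathcal E_\mu$ of eigenvalues such that $\mu_{\varphi_j}\to\mu$ as $E_j\to\infty$ in $\mathcal E_\mu$, and
\[
\#\{E\in\mathcal E_\mu:E\le X\}\ge X^{4/7}
\]
for arbitrarily large $X$.
\end{theorem}

We have not tried to optimize the exponent. The method also shows that for smooth metrics of negative curvature, no restriction on quantum limits beyond invariance can hold uniformly under a $C^2$ bound.

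\begin{theorem}\label{thm:smooth}
Let $\mu\in\M(g_0)$. There are smooth negatively curved metrics $g_n$, bounded in $C^2$ and converging to $g_0$ in $C^1\cap H^2$, and eigenfunctions $\phi_n$ of $g_n$ with eigenvalues tending to infinity, such that $\mu_{\phi_n}\to\mu$.
\end{theorem}

\subsection{Discussion}
Jakobson and Zelditch \cite{JZ} proved that on the round sphere every invariant measure is a quantum limit. There the flow is periodic and the eigenspaces are large. Theorem~\ref{thm:main} gives the analogous conclusion for an ergodic flow and a simple spectrum. We know of no earlier Laplacian with ergodic classical dynamics whose quantum limits are completely known and are not all equal to $\mu_L$.

For smooth metrics of negative curvature, Rudnick and Sarnak \cite{RS} conjectured that $\mathcal Q(g)=\{\mu_L\}$, and Lindenstrauss \cite{Lin} proved this for Hecke eigenfunctions on compact arithmetic surfaces. In general, quantum limits in negative curvature have positive entropy \cite{An,AN}, and on surfaces they have full support \cite{DJ,DJN}. Rivi\`ere \cite{Riv} showed that on a smooth surface of nonpositive curvature, the entropy of a quantum limit is at least half its mean Lyapunov exponent. This excludes $\mu_\gamma$ for every hyperbolic closed geodesic, so part (3) of Theorem~\ref{thm:main} is false for every smooth metric in $\G$. Some loss of regularity is therefore necessary. Our metrics are not explicit, and we have no negative upper bound for their curvature. They are not counterexamples to the conjecture of Rudnick and Sarnak.

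Exceptional sequences are known in several ergodic systems. For cat maps, half of the mass can lie on a periodic orbit \cite{FNdB}, and no more \cite{FN}. Donnelly \cite{Don} constructed localized quasimodes on surfaces containing a flat cylinder. The works closest to ours are those of Hassell and of Li and Zworski. Hassell \cite{Has}, with an appendix joint with Hillairet, proved that quantum unique ergodicity fails for almost every stadium and almost every member of a family of Donnelly surfaces. Li and Zworski \cite{LZ} recently found eigenfunctions concentrating in the rectangular part of almost every horizontally stretched Bunimovich billiard. These results concern one family of neutral orbits which is present in the geometry from the start. Our surfaces contain no flat open set, and all of their invariant measures have to be treated at once.

\subsection{Outline of the proofs}
The property of having an eigenfunction close to a given measure is stable under small changes of the metric. By a theorem of Sigmund \cite{Sig}, closed geodesics are dense among the invariant measures of a metric in $\G_0$. By Baire's theorem it is therefore enough, given $g\in\G_0$ and a closed geodesic $\gamma$, to find a nearby metric in $\G$ with high energy eigenfunctions concentrated near $\gamma$. Ergodicity is retained by the same category argument, as for polygons in \cite{KMS}.

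In Section~\ref{sec:flat} we change $g$ conformally so that it is flat near $\gamma$ and has a closed geodesic inside the flat region. Since $\gamma$ may cross itself many times, the result is an immersed flat cylinder. We cannot make the geodesic stable, because positive curvature would take us out of $\G$.

In Sections~\ref{sec:average} and~\ref{sec:tube} we produce the eigenfunctions. We start from Dirichlet modes of a thinner cylinder, as in the superscars of Bogomolny and Schmit \cite{BS}, and cut them off in a boundary layer. The resulting error is large in $L^2$. However, it can be moved to one arc away from the crossings, and there it lies in the range of a perturbation $(1+tV)g$ that keeps the curvature nonpositive. Spectral averaging, a tool from the theory of random operators \cite{SW,CH}, then shows that for most $t$ there is an eigenvalue within $o(1)$ of the expected energy. As in Hassell's argument \cite{Has}, eigenvalues that move quickly with $t$ are rarely in so short a window. The eigenvalue we have found therefore moves slowly, which means that its eigenfunction has little mass away from the cylinder.

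Section~\ref{sec:proofs} contains the category argument. Quantum ergodicity and positivity of the entropy for $C^{1,1}$ metrics are verified in the appendices.

\subsection{Notation}
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\ll B\ll A$. In Sections~\ref{sec:flat}--\ref{sec:tube}, norms, distances, $\nabla$ and $\Delta$ refer to the smooth metric $g$ fixed at the start of the section, and $\|\cdot\|$ is the $L^2$ norm. Implied constants may depend on all fixed data, but not on the parameters $w$, $\lambda$, $E$, $t_0$, $\delta$, $v$, or on the quasimode. Closed geodesics are primitive, and we use the same letter for a geodesic and its image.

\section{Flattening a closed geodesic}\label{sec:flat}

Call a closed geodesic $\gamma$ of a smooth nonpositively curved metric \emph{admissible} if
\begin{itemize}
\item the curvature vanishes in a neighborhood of $\gamma$, and
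\item at some point which $\gamma$ visits once per period, the components of $M\setminus\gamma$ on the left and on the right both contain points of negative curvature.
\end{itemize}

Throughout this section we fix $g=e^{2\sigma}g_0\in\G_0$ and a closed geodesic $\gamma$ of $g$, of length $L$. Let $N_w$ be the open $w$-neighborhood of $\gamma$, and let $\partial_n$ be the normal derivative along the parametrized curve $\gamma$.

\begin{proposition}\label{prop:flat}
For all small $w>0$ there is a smooth metric $g_w=e^{2\sigma_w}g_0\in\G$, with $\nabla_0^2\sigma_w<g_0$, which has an admissible closed geodesic and is negatively curved outside $N_{\sqrt w}$. Moreover, $g_w\to g$ in $\G$ as $w\to0$.
\end{proposition}

Put $\kappa=-K_g>0$. The curvature of $e^{2\psi}g$ is $-e^{-2\psi}(\kappa+\Delta\psi)$. We need to make it vanish on $N_w$ while bending $\gamma$ by much less than $w$.

\subsection{Preliminary lemmas}
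We begin with an approximate solution.

\begin{lemma}\label{lem:approx}
Fix $\eta>0$. For all small $w$ there are smooth functions $\kappa_1$ and $\psi_1$ on $M$ such that
\begin{enumerate}
\item $0\le\kappa_1\ll1$, with $\kappa_1=0$ on $N_w$ and $\kappa_1=\kappa$ outside $N_{\sqrt w}$;
\item $\|\psi_1\|_{C^1}\to0$ as $w\to0$, $\nabla^2\psi_1\le\eta g$, and $\partial_n\psi_1=0$ along $\gamma$;
\item $R=\kappa_1-\kappa-\Delta\psi_1$ satisfies $\|R\|_{L^{3/2}}\ll w^{4/3}$ and $\|R\|_{C^{1/8}}\ll w^{1/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $\gamma$ has finitely many multiple points, and its branches cross transversally at each. Let $r$ be the distance to the set of these points. (If there are none, omit all terms involving $r$.) In Fermi coordinates $(s,y)$ along $\gamma$ we have $g=dy^2+J^2ds^2$ with $J=1+O(y^2)$.

Fix an even smooth function $\theta$, supported in some interval $[-A,A]$, with
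\[
\theta=1\text{ on }[-1,1],\qquad -\frac{\eta}{2\|\kappa\|_\infty}\le\theta\le1,\qquad\int\theta=0.
\]
Then $\theta=\Theta''$ for an even function $\Theta$ supported in $[-A,A]$. Fix also a smooth $\beta_0:\R\to[0,1]$ equal to $0$ on $(-\infty,2/3]$ and to $1$ on $[3/4,\infty)$, and put $\beta(r)=\beta_0(\log r/\log w)$. Thus $\beta=1$ for $r\le w^{3/4}$, $\beta=0$ for $r\ge w^{2/3}$, and $r^i\beta^{(i)}(r)\ll1/\log(1/w)$ for each $i\ge1$.

For small $w$, a point with $r\ge w^{3/4}/2$ has at most one pair of Fermi coordinates with $|y|\le Aw$. Hence
\[
\kappa_1=\kappa\,(1-\beta(r))\,(1-\theta(y/w))
\]
is a well defined smooth function, the last factor being $1$ away from $\gamma$. It satisfies (1), and
\[
\kappa_1-\kappa=-\kappa\beta-\kappa(1-\beta)\theta(y/w).
\]
We treat these two terms separately.

\emph{The crossings.} Fix $r_0>0$ so small that the discs of radius $r_0$ about the multiple points are embedded and disjoint, and meet $\gamma$ only in diameters. Define $Q$ by
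\[
Q'(r)=\frac1r\int_0^r\beta(\tau)\tau\,d\tau,\qquad Q(r_0)=0.
\]
Then $Q''+Q'/r=\beta$ and $0\le Q'\le\min(r,w^{4/3}/r)$. Near $r=0$ the function $Q-r^2/4$ is constant. For $r\ge w^{2/3}$ we have $Q=m\log(r/r_0)$ with $m\le w^{4/3}$. Integration by parts gives $Q'/r=\beta/2+o(1)$, so $Q''\ge-o(1)$ uniformly.

On the disc about a multiple point $p$ put $\psi'=-\kappa(p)\chi(r)Q(r)$, where $\chi$ is a fixed cutoff equal to $1$ for $r\le r_0/2$ and to $0$ near $r_0$. Put $\psi'=0$ elsewhere. Then $\|\psi'\|_{C^1}\to0$, and $\partial_n\psi'=0$ because $\psi'$ is radial. Since $\nabla^2r\ge0$, we also have $\nabla^2\psi'\le o(1)g$.

Write $\Delta r=1/r+j$, where $j\ll r$ and $\nabla j\ll1$. Then $R'=-\kappa\beta-\Delta\psi'$ equals $-(\kappa-\kappa(p))\beta+\kappa(p)\chi jQ'$, up to terms from derivatives of $\chi$ which are $O(w^{4/3})$ in $C^1$. Therefore
\begin{equation}\label{eq:Rone}
R'\ll r\beta+w^{4/3},\qquad\nabla R'\ll1.
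\end{equation}
In particular $\|R'\|_\infty\ll w^{2/3}$ and $\|R'\|_{L^{3/2}}\ll w^{4/3}$.

\emph{The edges.} Let $\alpha(s)$ be the value of $\kappa(1-\beta)$ at $\gamma(s)$, and put
\[
\psi''=-w^2\alpha(s)\Theta(y/w).
\]
This is again a well defined smooth function on $M$, with $\|\psi''\|_{C^1}\to0$. As $\Theta$ is even, $\partial_n\psi''=0$. On the strip $|y|\le Aw$ put $\Lambda=w^{-3/4}$ where $r\le2w^{2/3}$, and $\Lambda=1$ elsewhere. The derivatives of order $i\le3$ of $\kappa(1-\beta)$ and of $\alpha$ are $O(\Lambda^i)$, and $w\Lambda\le w^{1/4}$. Hence
\[
\nabla^2\psi''=-\alpha(s)\theta(y/w)\,dy^2+O(w\Lambda)\le(\eta/2+o(1))g.
\]
Likewise $R''=-\kappa(1-\beta)\theta(y/w)-\Delta\psi''$ is supported in the strip, and
\begin{equation}\label{eq:Rtwo}
R''\ll w\Lambda,\qquad\nabla R''\ll\Lambda.
\end{equation}
The part of the strip where $\Lambda\ne1$ has area $O(w^{5/3})$, so
\[
\int|R''|^{3/2}\ll w\cdot w^{3/2}+w^{5/3}\cdot w^{3/8}\ll w^2.
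\]

Now $\psi_1=\psi'+\psi''$ satisfies (2), and $R=R'+R''$ satisfies the first bound in (3). By \eqref{eq:Rone} and \eqref{eq:Rtwo}, $R\ll w^{1/4}$ and $\nabla R\ll w^{-3/4}$. Interpolation gives the second bound.
\end{proof}

The next lemma will be used to cancel the total turning of $\gamma$.

\begin{lemma}\label{lem:flux}
There is $\psi_*\in C^\infty(M)$, harmonic in a neighborhood of $\gamma$, with $\int_0^L\partial_n\psi_*\,ds=1$.
\end{lemma}

\begin{proof}
The functional $\psi\mapsto\int_0^L\partial_n\psi\,ds$ is continuous on $H^2(M)$ and vanishes on constants. It is not zero, as one sees by testing near a simple point of $\gamma$. So it has the form $\int h\,\Delta\psi$ with a nonconstant $h\in L^2(M)$. Since $\gamma$ has measure zero, there is $F\in C_c^\infty(M\setminus\gamma)$ with $\int F=0$ and $\int hF=1$. Solve $\Delta\psi_*=F$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:flat}}
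Fix $F_0\in C_c^\infty(M\setminus\gamma)$ of integral one, and let $\psi_2$ be the solution of mean zero of
\[
\Delta\psi_2=R-\Big(\int R\Big)F_0.
\]
Lemma~\ref{lem:approx}(3), the Schauder and $L^p$ estimates, and the trace theorem give
\[
\|\psi_2\|_{C^2}\ll w^{1/8},\qquad\int_0^L|\partial_n\psi_2|\,ds\ll\|\psi_2\|_{W^{2,3/2}}\ll w^{4/3}.
\]
Put
\[
\psi=\psi_1+\psi_2-\Big(\int_0^L\partial_n\psi_2\,ds\Big)\psi_*,\qquad g_w=e^{2\psi}g.
\]
The difference between $\kappa+\Delta\psi$ and $\kappa_1$ is $O(w^{4/3})$ and is supported in a fixed compact set disjoint from $\gamma$. So for small $w$ the metric $g_w$ is nonpositively curved, flat on $N_w$, and negatively curved outside $N_{\sqrt w}$.

We have $\psi\to0$ in $C^1$. Since $\Delta\psi$ is bounded and tends to zero off $\gamma$, also $\psi\to0$ in $H^2$. Moreover, $\nabla_0^2\psi=\nabla^2\psi+O(|d\psi|)\le(\eta+o(1))g$. If $\eta$ was chosen small enough, then $\nabla_0^2(\sigma+\psi)<g_0$. Thus $g_w\in\G$ and $g_w\to g$.

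It remains to find the closed geodesic. The geodesic curvature of $\gamma$ for $g_w$, times the element of arc length, is $\pm\partial_n\psi\,ds$, and
\begin{equation}\label{eq:turning}
\int_0^L\partial_n\psi\,ds=0,\qquad\int_0^L|\partial_n\psi|\,ds\ll w^{4/3}.
\end{equation}
Use the Fermi coordinates to pull $g_w$ back to the strip $\R\times(-w,w)$. The result is flat, so there is a local isometry $\dev$ from the strip to $\mathbb C$. It takes the shift $s\mapsto s+L$ to a rigid motion. The angle of this motion is the total turning of the curve $c(s)=\dev(s,0)$ over one period, which is zero by \eqref{eq:turning}. So the motion is a translation. Normalize $\dev$ so that $c(0)=0$ and $c(L)>0$. By \eqref{eq:turning} again,
\[
\arg c'(s)\ll w^{4/3},\qquad\operatorname{Im}c(s)\ll w^{4/3}.
\]

The exponential map at $(s,0)$ provides a branch of $\dev^{-1}$ on the disc of radius $w/2$ about $c(s)$. Let $\gamma_w(s)\in M$ be the image of $\operatorname{Re}c(s)$ under this branch. The curve $\gamma_w$ has period $L$. It develops onto the real axis, traversed monotonically, so it is a reparametrized closed geodesic of $g_w$. It stays within $O(w^{4/3})$ of $\gamma$, and hence inside the flat region $N_w$.

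The Christoffel symbols of $g_w$ are bounded uniformly in $w$, so the direction of $\gamma_w$ at time $s$ tends uniformly to that of $\gamma$. Consequently $\gamma_w$ crosses a fixed small disc about a simple point of $\gamma$ exactly once. It cuts that disc into two parts, both containing points outside $N_{\sqrt w}$. Thus $\gamma_w$ is admissible. \qed

\section{Averaging over the metric}\label{sec:average}

In this section $g$ is a smooth metric on $M$ and $V\ge0$ is a fixed $C^{1,1}$ function. The eigenfunctions of the metric $(1+tV)g$ are the solutions of
\[
-\Delta\varphi=E(1+tV)\varphi,
\]
normalized by $\langle(1+tV)\varphi,\varphi\rangle=1$. Suppose that
\[
E\ge4,\qquad0<\delta\le1,\qquad v>0,\qquad t_0\ge E^{-1/2},\qquad t_0\|V\|_\infty\le1.
\]
Call $t\in[0,t_0]$ \emph{good} if $(1+tV)g$ has an eigenvalue in $[E-\delta,E+\delta]$, and every normalized eigenfunction with an eigenvalue in this interval satisfies $\langle V\varphi,\varphi\rangle\le v$.

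\begin{proposition}\label{prop:average}
Let $u\in H^2(M)$ be nonzero and suppose that
\[
(-\Delta-E)u=V^{1/2}F+e,\qquad F,e\in L^2(M).
\]
Then the proportion of $t\in[0,t_0]$ which are not good is
\[
\ll\frac\delta v+\frac1{\delta^2\|u\|^2}\Big(\frac{\|F\|^2}{t_0E}+t_0E\,\|V^{1/2}u\|^2+\|e\|^2\Big).
\]
\end{proposition}

The operators $-(1+tV)^{-1/2}\Delta(1+tV)^{-1/2}$, with domain $H^2$, form a self-adjoint holomorphic family of type (A) with compact resolvent. By \cite[Theorem~VII.3.9]{Kato} we may choose eigenvalues $E_j(t)$ and a complete orthonormal system of eigenfunctions $\varphi_j(t)$ of $(1+tV)g$ which are analytic on $[0,t_0]$. In this section the eigenvalues are labelled by analytic branches.

Since $\Delta$ is symmetric,
\begin{equation}\label{eq:green}
E_j(t)\langle(1+tV)\varphi_j(t),\varphi_k(t')\rangle=E_k(t')\langle(1+t'V)\varphi_j(t),\varphi_k(t')\rangle.
\end{equation}
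Differentiating at $t=t'$ shows that $E_j'\delta_{jk}+E_j\langle V\varphi_j,\varphi_k\rangle=0$ whenever $E_j=E_k$. In particular,
\begin{equation}\label{eq:speed}
E_j'=-E_jv_j,\qquad v_j:=\|V^{1/2}\varphi_j\|^2\in[0,\|V\|_\infty].
\end{equation}
Moreover,
\begin{equation}\label{eq:orth}
\langle V\varphi_j(t),\varphi_k(t')\rangle=0\qquad\text{if }j\ne k\text{ and }E_j(t)=E_k(t')>0.
\end{equation}
This follows from \eqref{eq:green} if $t\ne t'$, and from its derivative if $t=t'$.

The following is a version of the spectral averaging estimate, cf.\ \cite{SW,CH}.

\begin{lemma}\label{lem:average}
For every $F\in L^2(M)$,
\[
\int_0^{t_0}\sum_{j:\,|E_j(t)-E|>\delta}\frac{|\langle F,V^{1/2}\varphi_j(t)\rangle|^2}{(E_j(t)-E)^2}\,dt\le\frac{8\|F\|^2}{\delta E}.
\]
\end{lemma}

\begin{proof}
By Bessel's inequality, the terms with $E_j(t)\le E/2$ contribute at most
\[
4t_0\|V\|_\infty\|F\|^2/E^2\le4\|F\|^2/(\delta E).
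\]
Among the other terms, a constant branch has $V^{1/2}\varphi_j=0$ by \eqref{eq:speed}, and contributes nothing. A nonconstant branch is strictly decreasing, with finitely many critical points. On it we substitute $x=E_j(t)$, so that $|dx|=xv_j\,dt$. The total contribution becomes
\[
\int_{\substack{x>E/2\\|x-E|>\delta}}\ \sum_j\frac{|\langle F,V^{1/2}\varphi_j(t_j(x))\rangle|^2}{\|V^{1/2}\varphi_j(t_j(x))\|^2}\,\frac{dx}{x(x-E)^2},
\]
where $j$ runs over the nonconstant branches that take the value $x$, and $E_j(t_j(x))=x$. By \eqref{eq:orth} and Bessel's inequality, the sum is at most $\|F\|^2$ for almost every $x$. The integral is therefore at most $4\|F\|^2/(\delta E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:average}]
Pairing the equation for $u$ with $\varphi_j(t)$ gives
\[
(E_j-E)\langle(1+tV)u,\varphi_j\rangle=\langle F,V^{1/2}\varphi_j\rangle-tE\langle V^{1/2}u,V^{1/2}\varphi_j\rangle+\langle e,\varphi_j\rangle.
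\]
Parseval's identity gives $\sum_j|\langle(1+tV)u,\varphi_j\rangle|^2\ge\|u\|^2$ and $\sum_j|\langle e,\varphi_j\rangle|^2\le\|e\|^2$. So if there is no eigenvalue in $[E-\delta,E+\delta]$, then
\[
\|u\|^2\le3\sum_j\frac{|\langle F,V^{1/2}\varphi_j\rangle|^2+t_0^2E^2|\langle V^{1/2}u,V^{1/2}\varphi_j\rangle|^2}{(E_j-E)^2}+\frac{3\|e\|^2}{\delta^2}.
\]
Integrate over the set of such $t$, and apply Lemma~\ref{lem:average} to $F$ and to $V^{1/2}u$. This bounds their proportion by the second term in the proposition.

Next we bound the set of $t$ for which some branch has $|E_j(t)-E|\le\delta$ and $v_j(t)>v$. By \eqref{eq:speed} and monotonicity, each branch contributes a set of measure $O(\delta/(vE))$. Also by \eqref{eq:speed}, only branches with
\[
E-\delta\le E_j(0)\le(E+\delta)e^{t_0\|V\|_\infty}
\]
contribute. The counting function of the smooth metric $g$ is $cX+O(X^{1/2})$ by Weyl's law \cite{Hor}, so there are $O(t_0E+E^{1/2})=O(t_0E)$ such branches. The set in question thus has proportion $O(\delta/v)$.

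Every remaining $t$ is good, since by \eqref{eq:orth} the form $\langle V\cdot,\cdot\rangle$ is diagonal on each eigenspace in the basis $\varphi_j(t)$.
\end{proof}

\section{Eigenfunctions near an admissible geodesic}\label{sec:tube}

In this section $g=e^{2\sigma}g_0\in\G$ is a smooth metric with $\nabla_0^2\sigma<g_0$, and $\gamma$ is an admissible closed geodesic of $g$, of length $L$.

\begin{proposition}\label{prop:tube}
Let $\mathcal K$ be a compact subset of $\{K_g<0\}$, and let $\varepsilon>0$. For all large $X$ there is $g'\in\G$, within distance $\varepsilon$ of $g$, with the following property. The metric $g'$ has at least $X^{4/7}$ distinct eigenvalues in $(X/7,X)$ all of whose normalized eigenfunctions have mass at most $\varepsilon$ on $\mathcal K$.
\end{proposition}

Since $M$ is oriented and flat near $\gamma$, for small $W$ the normal exponential map
\[
\iota:(\R/L\Z)\times(-W,W)\to M
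\]
is a local isometry from the flat cylinder, whose coordinates we call $(s,y)$. Its fibers have bounded cardinality. Let $\gamma(s_0)$ be the point in the definition of admissibility. After shrinking $W$, there is an open interval $I\ni s_0$ such that each point of $\iota(I\times(-W,W))$ has exactly one preimage. Fix a compact interval $I'\subset I$ with nonempty interior.

\subsection{Preliminary lemmas}
We first construct the perturbation.

\begin{lemma}\label{lem:wall}
There are $a\in(0,W/4)$ and a $C^{1,1}$ function $V\ge0$ on $M$ such that
\begin{enumerate}
\item $V>0$ on $\mathcal K$, and $(1+tV)g\in\G$ for all small $t\ge0$;
\item $V(\iota(s,y))\ll\max(|y|-a,0)^2$ for all $s$ and $|y|\le W/2$;
\item $V(\iota(s,y))\gg(|y|-a)^2$ for $s\in I'$ and $a\le|y|\le W/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By admissibility, the points $\iota(s_0,\pm W/2)$ can be joined, by paths in $M\setminus\gamma$, to points $p_\pm$ of negative curvature. Choose $a<W/4$ less than the distance from these paths to $\gamma$, and let
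\[
D=\{x\in M:\dist(x,\gamma)>a\}.
\]
Choose $b\ge0$ in $C_c^\infty(\{K_g<0\})$ which is positive on $\mathcal K\cup\{p_+,p_-\}$. Its support lies at distance at least $W$ from $\gamma$. The open set $D$ satisfies the exterior ball condition, so there is a continuous function $G$ on $M$ with
\[
-\Delta G=b\ \text{ in }D,\qquad G=0\ \text{ outside }D.
\]
By the maximum principle $G\ge0$, and $G>0$ on each component of $D$ which meets $\{b>0\}$. We take $V=G^2$, so that $V>0$ on $\mathcal K$.

The function $G\circ\iota$ is continuous, nonnegative, and harmonic wherever it is positive. Hence it is subharmonic on the cylinder. It vanishes for $|y|\le a$. Comparison with a linear function of $y$ on each of the annuli $a\le\pm y\le W/2$ gives $G\circ\iota\ll|y|-a$ there, which proves (2).

The rectangles $I\times\{a<\pm y<W\}$ map into the components of $D$ containing $p_\pm$. On them $G\circ\iota$ is positive and harmonic, and it vanishes on the sides $y=\pm a$. Hopf's lemma gives (3).

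By (2), $G\ll\dist(\cdot,\partial D)$ near $\partial D$. The interior estimates for harmonic functions then give $\nabla G\ll1$ and $\nabla^2G\ll1/\dist(\cdot,\partial D)$ in $D$. Thus $\nabla V=2G\nabla G$ is continuous on $M$, vanishes outside $D$, and has bounded derivative in $D$. So $V\in C^{1,1}$.

Finally, $(1+tV)g=e^{2\psi}g$ with $\psi=\frac12\log(1+tG^2)$, and $\|\psi\|_{C^{1,1}}\ll t$. For small $t$ this preserves the inequality $\nabla_0^2\sigma<g_0$, and also the negativity of the curvature on $\supp b$. On $D\setminus\supp b$ we have
\[
\Delta\psi=\frac{t(1-tG^2)|\nabla G|^2}{(1+tG^2)^2}\ge0,
\]
and $\psi=0$ outside $D$. So the curvature stays nonpositive almost everywhere.
\end{proof}

For large $\lambda$ put $\ell=\lambda^{-1/3}$, and consider the pairs $(\omega,k)$ with
\begin{equation}\label{eq:pairs}
\omega\in\frac{2\pi}L\Z,\quad\lambda\le\omega\le2\lambda,\qquad k\in\frac{\pi}{2a}\Z,\quad0<k\le\lambda^{3/20}.
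\end{equation}
There are $\asymp\lambda^{23/20}$ of them. The numbers $\omega^2+k^2$ lie in $[\lambda^2,5\lambda^2]$, and those belonging to different pairs differ by $\gg1$.

\begin{lemma}\label{lem:quasi}
For each pair in \eqref{eq:pairs} there is $u\in C^\infty(M)$ with $\|u\|\gg1$ and
\[
(-\Delta-\omega^2-k^2)u=V^{1/2}F+e,
\]
where
\[
\|F\|^2\ll k^2\ell^{-3},\qquad\|V^{1/2}u\|^2\ll k^2\ell^5,\qquad\|e\|^2\ll k^2\ell.
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
f(y)=\sin(k(y+a))\,\zeta\Big(\frac{|y|-a}\ell\Big),\qquad z=-f''-k^2f.
\]
The sine vanishes at $y=\pm a$, so $f\ll k\ell$ for $|y|\ge a$. The function $z$ is supported in the layer $\ell\le|y|-a\le2\ell$. As $k\ell\le1$, we have $z^{(i)}\ll k\ell^{-1-i}$ for $i\le2$.

The layer runs through the other branches of the cylinder, on which $V$ vanishes. We therefore move the error to $I'$. Fix a smooth function $q$ on $\R/L\Z$ of mean one, supported in $I'$, and a periodic function $p$ with $p'=1-q$. Define
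\[
U(s,y)=e^{i\omega s}\Big(f(y)+\frac{p(s)z(y)}{2i\omega}\Big).
\]
A direct computation gives
\begin{equation}\label{eq:U}
(-\partial_s^2-\partial_y^2-\omega^2-k^2)U=e^{i\omega s}q(s)z(y)-e^{i\omega s}\,\frac{p''z+pz''+k^2pz}{2i\omega}.
\end{equation}

Let $\iota_*$ denote summation over the fibers of $\iota$. On compactly supported functions it commutes with the Laplacian, and it is bounded on $L^2$. Put $u=\iota_*U$. On $\iota(I\times(-a,a))$ we have $|u|=|\sin(k(y+a))|$, so $\|u\|\gg1$.

Write the images under $\iota_*$ of the two terms in \eqref{eq:U} as $V^{1/2}F$ and $e$, with $F=0$ off the support of the first. By Lemma~\ref{lem:wall}(3), $V\gg\ell^2$ on that support, which has area $O(\ell)$. Hence
\[
\|F\|^2\ll(k/\ell)^2\cdot\ell^{-2}\cdot\ell=k^2\ell^{-3}.
\]
Since $\lambda=\ell^{-3}$, the second term in \eqref{eq:U} is $O(k)$. It is supported in the layer, so $\|e\|^2\ll k^2\ell$.

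Finally, by Lemma~\ref{lem:wall}(2), the product $(V\circ\iota)|U|^2$ is supported in $0\le|y|-a\le2\ell$. There $V\circ\iota\ll\ell^2$ and $U\ll k\ell$. This gives $\|V^{1/2}u\|^2\ll k^2\ell^5$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:tube}}
Let $X=6\lambda^2$. For each pair in \eqref{eq:pairs} apply Proposition~\ref{prop:average} with
\[
E=\omega^2+k^2,\qquad t_0=\lambda^{-2/3},\qquad\delta=\lambda^{-1/100},\qquad v=\lambda^{-1/200}.
\]
Then $t_0E\asymp\ell^{-4}$. By Lemma~\ref{lem:quasi}, the proportion of $t\in[0,t_0]$ which are not good is
\[
\ll\frac\delta v+\frac{k^2\ell}{\delta^2}\ll\lambda^{-1/200}+\lambda^{-1/30+1/50}=o(1).
\]
By Fubini's theorem, some $t\in[0,t_0]$ is good for at least half of the pairs. Put $g'=(1+tV)g$. For large $\lambda$ this metric lies in $\G$ and is within $\varepsilon$ of $g$.

The intervals $[E-\delta,E+\delta]$ are disjoint and contained in $(X/7,X)$. So we obtain $\gg\lambda^{23/20}$ distinct eigenvalues, and this exceeds $X^{4/7}$ for large $\lambda$ because $23/20>8/7$. Each corresponding normalized eigenfunction has mass at most $2v/\min_{\mathcal K}V$ on $\mathcal K$, which tends to zero. \qed

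\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Limits of eigenfunctions of varying metrics}
Fix real functions $f_1,f_2,\ldots\in C^\infty(S^*M)$ which are dense in the real continuous functions. For linear functionals $\mu,\nu$ on $C^\infty(S^*M)$ put
\[
d(\mu,\nu)=\sum_{i\ge1}2^{-i}\min(1,|\mu(f_i)-\nu(f_i)|).
\]
On probability measures this induces the weak topology. The next lemma is the usual invariance theorem. Its proof needs only one derivative of the metric, cf.\ \cite{LP}.

\begin{lemma}\label{lem:limit}
Let $g_n\to g$ in $\G$, and let $\phi_n$ be real normalized eigenfunctions of $g_n$ with eigenvalues tending to infinity. Along a subsequence, $\mu_{\phi_n}(f)\to\mu(f)$ for all $f\in C^\infty(S^*M)$, where $\mu\in\M(g)$. The projection of $\mu$ to $M$ is the weak limit of the measures $\phi_n^2\,dA_{g_n}$.
\end{lemma}

\begin{proof}
Write $g_n=\rho_ng_0$ and $g=\rho g_0$, and let $h^{-2}$ be the eigenvalue of $\phi_n$. Then
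\[
(-h^2\Delta_0-\rho_n)\phi_n=0.
\]
Pass to a subsequence along which $\phi_n$ has a semiclassical measure $\nu$ on $T^*M$, taken in $L^2(g_0)$ (see \cite[Chapter~5]{Zw}). Since $h^2\Delta_0\phi_n$ is bounded in $L^2$, no mass escapes to infinity. Since $\rho_n\to\rho$ uniformly, $\nu$ is carried by $\Sigma=\{|\xi|_{g_0}^2=\rho(x)\}$, which we identify with $S^*M$. It follows that $\mu_{\phi_n}$ tends to the probability measure $\mu=\rho\nu$, whose projection is as stated. As $\phi_n$ is real, $\mu$ is invariant under time reversal.

For $a\in C_c^\infty(T^*M)$, the kernel of the semiclassical quantization $\Op_h(a)$ is $O(h^{-2}(1+\dist(x,x')/h)^{-4})$. Schur's test gives $\|[\Op_h(a),\chi]\|\ll_ah\|\chi\|_{C^1}$ for every $\chi\in C^1(M)$. In the identity
\[
h^{-1}\langle[-h^2\Delta_0-\rho_n,\Op_h(a)]\phi_n,\phi_n\rangle_{L^2(g_0)}=0
\]
we may therefore replace $\rho_n$ by a smooth function $\tilde\rho$, at the cost of $O(\|\rho_n-\tilde\rho\|_{C^1})$. Letting $n\to\infty$, and then $\tilde\rho\to\rho$ in $C^1$, we get
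\[
\int\{|\xi|_{g_0}^2-\rho,a\}\,d\nu=0.
\]
On $\Sigma$ the Hamiltonian vector field of $|\xi|^2_{g_0}-\rho$ is $2\rho X_g$. Hence $\int X_gf\,d\mu=0$ for all smooth $f$ on $S^*M$.

To deduce invariance, approximate $X_g$ uniformly by smooth vector fields $Y$ with bounded Lipschitz constants, and let $\Psi^t$ be the flow of $Y$. Then
\[
\frac d{dt}\int f\circ\Psi^t\,d\mu=\int(Y-X_g)(f\circ\Psi^t)\,d\mu,
\]
which tends to zero uniformly for bounded $t$. Since $\Psi^t\to\Phi_g^t$, the measure $\mu$ is invariant under $\Phi^t_g$.
\end{proof}

\subsection{Metrics with eigenfunctions near a given measure}
Let $E_j(g)$ be the eigenvalues of $g$ in increasing order, with multiplicity. Given a probability measure $\nu$ on $S^*M$, $\varepsilon>0$ and $n\ge1$, define $\U(\nu,\varepsilon,n)\subset\G$ as follows. A metric $g$ belongs to it if, for some $X>n$, there are at least $X^{4/7}$ indices $j$ such that $n<E_j(g)<X$ and
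\[
d(\mu_\varphi,\nu)<\varepsilon\quad\text{for every real normalized eigenfunction $\varphi$ with eigenvalue }E_j(g).
\]

\begin{lemma}\label{lem:open}
The set $\U(\nu,\varepsilon,n)$ is open in $\G$.
\end{lemma}

\begin{proof}
Let $g_i\to g\in\U(\nu,\varepsilon,n)$, and let $j$ be one of the indices in the definition. By the min-max principle, $E_j(g_i)\to E_j(g)$. Any sequence of real normalized eigenfunctions $\phi_i$ of $g_i$ with eigenvalues $E_j(g_i)$ is bounded in $H^2$. So a subsequence converges in $L^2$ to a normalized eigenfunction $\varphi$ of $g$ with eigenvalue $E_j(g)$, and along it $d(\mu_{\phi_i},\nu)\to d(\mu_\varphi,\nu)<\varepsilon$. Hence $j$ has the required property for $g_i$ once $i$ is large.
\end{proof}

We use the following theorem of Sigmund \cite{Sig}: for the geodesic flow of a smooth closed manifold of negative curvature, the invariant probability measures carried by single closed orbits are weakly dense in the set of all invariant probability measures. After symmetrizing, the measures $\mu_\gamma$ are dense in $\M(g)$ for every $g\in\G_0$.

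\begin{proposition}\label{prop:dense}
Let $g\in\G_0$, and suppose that $d(\mu,\nu)<\varepsilon$ for some $\mu\in\M(g)$. Then $g$ lies in the closure of $\U(\nu,\varepsilon,n)$ for every $n$.
\end{proposition}

\begin{proof}
By Sigmund's theorem there is a closed geodesic $\gamma$ of $g$ with $d(\mu_\gamma,\nu)<\varepsilon$. For small $w$ let $g_w$ be the metric of Proposition~\ref{prop:flat}. Apply Proposition~\ref{prop:tube} to $g_w$, with $\mathcal K=M\setminus N_{\sqrt w}$, with $w$ in place of $\varepsilon$, and with some $X_w>7/w$. We obtain metrics $g_w'\to g$ in $\G$, and sets $\mathcal E_w\subset(1/w,X_w)$ of at least $X_w^{4/7}$ eigenvalues of $g'_w$. Every normalized eigenfunction with eigenvalue in $\mathcal E_w$ has mass at most $w$ outside $N_{\sqrt w}$.

Take any sequence of such real eigenfunctions with $w\to0$. By Lemma~\ref{lem:limit}, a subsequence converges to a measure in $\M(g)$ whose projection is carried by $\gamma$. The support of this measure is invariant, so it consists of directions whose geodesics lie entirely in $\gamma$. Such a geodesic is tangent to $\gamma$ at a simple point, so it is $\gamma$ or its reverse. By symmetry under time reversal, the limit is $\mu_\gamma$.

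It follows that $d(\mu_\varphi,\mu_\gamma)\to0$ as $w\to0$, uniformly over these eigenfunctions. Hence $g_w'\in\U(\nu,\varepsilon,n)$ for all small $w$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:count}}
We define $\G^*$ as the intersection of the following countably many dense $G_\delta$ sets. It is dense by Baire's theorem.

\smallskip
(a) \emph{Curvature.} For each $n$, take the metrics for which $\{1+\Delta_0\sigma=0\}$ has $g_0$-area less than $1/n$. This set contains $\G_0$. It is open, because for such a metric the set $\{1+\Delta_0\sigma\le\eta\}$ has area less than $1/n$ for some $\eta>0$, and $\Delta_0\sigma$ varies continuously in $L^2$.

\smallskip
(b) \emph{Weak mixing.} The flow is weak mixing if and only if $\Phi_g^t\times\Phi_g^t$ is ergodic. By the mean ergodic theorem, this means that
\[
\inf_{T\ge1}\Big\|\frac1T\int_0^TF\circ(\Phi_g^t\times\Phi_g^t)\,dt-\int F\,d(\mu_L\otimes\mu_L)\Big\|_{L^2(\mu_L\otimes\mu_L)}=0
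\]
for all $F$ in a countable dense subset of $C(S^*M\times S^*M)$. For fixed $T$ and $F$ the norm is continuous in $g$. So the weak mixing metrics form a $G_\delta$ set. It contains $\G_0$, since geodesic flows in negative curvature are mixing \cite{Anosov}.

\smallskip
(c) \emph{Simple spectrum.} For each $n$, take the open set of metrics with $E_0<E_1<\cdots<E_n$. Metrics with simple spectrum are $C^\infty$ dense in any conformal class \cite{BW}. As $\G_0$ is $C^\infty$ open in the conformal class of $g_0$, our set is dense in $\G$.

\smallskip
(d) \emph{Scarring.} Fix a countable dense set $\mathcal D$ of probability measures on $S^*M$. For $\nu\in\mathcal D$ and $n\ge1$, take
\[
\U(\nu,2/n,n)\ \cup\ \{g\in\G:\ d(\mu,\nu)>1/n\text{ for all }\mu\in\M(g)\}.
\]
The first set is open by Lemma~\ref{lem:open}. The second is open by compactness: if $g_i\to g$, then every limit point of measures $\mu_i\in\M(g_i)$ lies in $\M(g)$, because the flows converge. By Proposition~\ref{prop:dense}, each $g\in\G_0$ outside the second set lies in the closure of the first. So the union is open and dense.

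\smallskip
Let $g\in\G^*$. Part (1) of Theorem~\ref{thm:main} follows from (a), (b) and Lemma~\ref{lem:entropy}. Part (2) follows from (b), (c) and Lemma~\ref{lem:QE}. By (c) every eigenfunction is a multiple of a real one, so Lemma~\ref{lem:limit} gives $\mathcal Q(g)\subset\M(g)$.

Conversely, let $\mu\in\M(g)$. For each $n$ choose $\nu\in\mathcal D$ with $d(\mu,\nu)\le1/n$. Then (d) forces $g\in\U(\nu,2/n,n)$. So there are $X_n>n$ and a set $\mathcal E_n\subset(n,X_n)$ of at least $X_n^{4/7}$ eigenvalues, whose eigenfunctions satisfy $d(\mu_\varphi,\mu)<3/n$. Put $\mathcal E_\mu=\bigcup_n\mathcal E_n$. Each $\mathcal E_n$ is finite, so $d(\mu_{\varphi_j},\mu)\to0$ as $E_j\to\infty$ in $\mathcal E_\mu$. By Lemma~\ref{lem:limit} this gives $\mu_{\varphi_j}(f)\to\mu(f)$ for all smooth $f$. This proves part (3), and also Theorem~\ref{thm:count}. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
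We have $g_0\in\G_0$. By Proposition~\ref{prop:dense} and Lemma~\ref{lem:open}, the metrics of $\U(\mu,1/n,n)$ at distance less than $1/n$ from $g_0$ form a nonempty open subset of $\G$. Choose $g_n\in\G_0$ in this set, together with one of the eigenfunctions provided by the definition of $\U(\mu,1/n,n)$. Lemma~\ref{lem:limit} completes the proof. \qed

\appendix

\section{Quantum ergodicity for $C^{1,1}$ metrics}

The quantum ergodicity theorem is usually stated for smooth metrics. We give a proof for $\G$ by a variant of Zelditch's convexity argument \cite{Z96}.

\begin{lemma}\label{lem:QE}
Let $g\in\G$ have ergodic geodesic flow, and let $(\varphi_j)$ be a real orthonormal basis of eigenfunctions. Then $\mu_{\varphi_j}\to\mu_L$ along a subsequence of density one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:limit} and a diagonal argument, it is enough to show that for real $f$ and $\varepsilon>0$ the set
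\[
J=\{j:\operatorname{Re}\mu_{\varphi_j}(f)>\mu_L(f)+\varepsilon\}
\]
has density zero. Suppose that $J_N=J\cap[1,N]$ has at least $cN$ elements for arbitrarily large $N$, where $c>0$. By Lemma~\ref{lem:limit}, every limit point of $(\mu_{\varphi_j})$ lies in the compact convex set $\M(g)$. So along a sequence of such $N$, the averages of $\mu_{\varphi_j}$ over $J_N$ converge to some $\mu\in\M(g)$, and $\mu(f)\ge\mu_L(f)+\varepsilon$.

Write $g=\rho g_0$. Let $b\in C^\infty(S^*M)$ be real, and put $B=\Op(b)$ and $R_N=(1-N^{-1}\Delta_0)^{-1}$. Since $\rho$ is continuous, $B^*\rho B-\rho\Op(b^2)$ is compact on $L^2(g_0)$. Hence
\[
\mu_{\varphi_j}(b^2)=\|B\varphi_j\|_{L^2(g)}^2+o(1).
\]
We have $\varphi_j=R_N(\varphi_j+N^{-1}E_j\rho\varphi_j)$. By the min-max principle $E_j\ll N$ for $j\le N$, and the functions $\rho^{1/2}\varphi_j$ are orthonormal in $L^2(g_0)$. Therefore, in terms of the Hilbert--Schmidt norm on $L^2(g_0)$,
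\[
\sum_{j\le N}\|B\varphi_j\|^2_{L^2(g)}\ll\|BR_N\|_{\mathrm{HS}}^2\ll N\mu_L(b^2)+o(N).
\]
The last step is the local Weyl law for the smooth metric $g_0$ \cite[Chapter~15]{Zw}, and the implied constants do not depend on $b$. Thus $\mu(b^2)\ll c^{-1}\mu_L(b^2)$ for all $b$, so $\mu$ is absolutely continuous with respect to $\mu_L$. By ergodicity $\mu=\mu_L$, a contradiction.
\end{proof}

\section{Positive entropy}

Let $h(g)$ denote the entropy of $\Phi_g^1$ with respect to the Liouville measure of $g$.

\begin{lemma}\label{lem:entropy}
For every $g\in\G$ we have $h(g)\ge\int\sqrt{-K_g}\,d\mu_L>0$.
\end{lemma}

\begin{proof}
For smooth surfaces of negative curvature this inequality is due to Manning \cite{Man}. Choose $g_n\in\G_0$ tending to $g$. The curvatures converge in $L^2$, so it suffices to show that $h(g)\ge\limsup h(g_n)$.

The injectivity radius of $g_n$ is half its systole, so it is bounded below. In nonpositive curvature the time one map is entropy expansive, with constant one third of the injectivity radius, for the distance given by the maximal separation of two geodesics over unit time \cite[Proposition~3.3]{Kn}. By \cite[Theorem~3.5]{Bow}, any finite partition of smaller diameter computes the entropy. Hence there is one finite partition $\mathcal P$ of $S^*M$, with boundaries of measure zero, such that for all large $n$ and all $m$,
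\[
h(g_n)\le\frac1mH_{g_n}\Big(\bigvee_{i=0}^{m-1}\Phi_{g_n}^{-i}\mathcal P\Big).
\]
Here $H_{g_n}$ is the entropy of a partition for the Liouville measure of $g_n$. For fixed $m$ the right side converges to the same expression for $g$, since the flows and the Liouville densities converge uniformly. Letting $m\to\infty$ gives $\limsup h(g_n)\le h(g)$. Finally, $K_g$ does not vanish almost everywhere, because $\Delta_0\sigma$ has mean zero.
\end{proof}

\end{document}
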